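\documentclass[11pt,a4paper,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,fullpage,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\bw}{\mathbf w}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Smooth models for Smale flows]{Smooth models for Smale flows\\ and geodesic flows of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37D20; 37B05, 20F67, 22A22}
\keywords{Smale flow, expansive flow, Axiom A, hyperbolic group, groupoid homology.}

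\begin{document}

\begin{abstract}
We show that every Smale flow is conjugate, with its time parameter, to a locally maximal hyperbolic set of a $C^r$ flow for each finite $r$.
If a time change is allowed, every expansive flow without fixed points is a hyperbolic set of a polynomial vector field.
It follows that the geodesic flow of any non-elementary torsion-free hyperbolic group, linear or not, is a basic set of a real analytic Axiom~A flow on a sphere.
We also identify the unstable groupoid homology of an irreducible Smale flow with the cohomology of a compact manifold with boundary.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

In this paper we prove that the usual topological models of hyperbolic flows can always be placed inside smooth flows.
There are two versions of this statement, according to whether the time parameter may be changed.

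The \emph{Smale flows} of Pollicott \cite{Pol87}, also called metric Anosov flows, are the continuous time counterpart of Ruelle's Smale spaces \cite{Rue78}.
They axiomatize the dynamics on basic sets of Axiom~A flows, and the \emph{expansive flows} of Bowen and Walters \cite{BW72} retain still less structure.
Many examples come with no manifold at all.
Among them are the geodesic flows of $\mathrm{CAT}(-1)$ spaces \cite{CLT20}, and the geodesic flow that Gromov attached to an arbitrary hyperbolic group \cite{Gro87,Min05}.

The absence of a manifold is a real obstacle.
Proietti and Yamashita \cite{PY} proved a Poincar\'e duality theorem which computes the groupoid homology of an equivalence relation whose classes are Euclidean spaces.
Unstable manifolds of smooth flows are Euclidean, but unstable sets of Smale flows are typically fractal.
Similarly, the meromorphic continuation of zeta functions \cite{DG18} requires a smooth flow.

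Smooth models were known in special cases.
Up to orbit equivalence, Bowen \cite{Bow72} realized suspensions of shifts of finite type, and Shannon \cite{Sha} realized transitive topological Anosov flows in dimension three.
The closest work is by Delarue, Monclair, and Sanders \cite{DMS24,DMS25}, who embedded the geodesic flow of a torsion-free Anosov subgroup of a semisimple Lie group as a basic set of an analytic Axiom~A flow.
Their construction starts from a linear representation, which a hyperbolic group need not have \cite{CST19}.

\medskip
Our main results are the following. Flows are assumed to have no fixed points.

\begin{theoremA}[Theorem \ref{thm:orbit}]\label{thmA}
A flow on a compact metric space is expansive if and only if it is orbit equivalent to a hyperbolic set of a polynomial vector field on some Euclidean space.
\end{theoremA}

\begin{theoremA}[Theorem \ref{thm:time} and Corollary \ref{cor:sphere}]\label{thmB}
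Let $1\le r<\infty$.
Every Smale flow is conjugate, by a time-preserving homeomorphism, to a locally maximal hyperbolic set of a $C^r$ vector field.
An irreducible Smale flow is conjugate to a basic set of a structurally stable $C^r$ Axiom~A flow on a sphere.
\end{theoremA}

Thus Pollicott's axioms describe exactly the locally maximal hyperbolic sets of $C^r$ flows.
The regularity is optimal, since the statement fails for $r=\infty$ (Remark \ref{rem:sharp}).

\begin{theoremA}[Theorem \ref{thm:groups}]\label{thmC}
The geodesic flow of every non-elementary torsion-free hyperbolic group is orbit equivalent to a basic set of a structurally stable real analytic Axiom~A flow on a sphere.
\end{theoremA}

Finally, Theorem \ref{thmB} brings all irreducible Smale flows within the scope of the duality theorem of \cite{PY}.

\begin{theoremA}[Theorem \ref{thm:homology}]\label{thmD}
Let $G$ be the unstable \'etale groupoid of an irreducible Smale flow.
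There are an integer $n$ and a compact manifold with boundary $M$ such that
\[
H_k(G,\underline{\Z})\cong \tilde H^{n-k}(M;\Z)\quad\text{for all } k.
\]
In particular, the homology of $G$ is finitely generated.
\end{theoremA}

The idea behind Theorem \ref{thmA} is to draw the orbits as curves in $\R^m$, and to steer a particle by its own past and future.
By expansiveness, a rough picture of a long piece of trajectory determines the orbit near its middle very accurately.
We turn this into a steering law with small Lipschitz constant, and we store the trajectory in finitely many linear differential equations.
The main difficulty is the flow direction.
A transverse perturbation causes a drift in time proportional to the length of the piece, while the accuracy improves at no definite rate.
We avoid the drift by making the steering law insensitive to reparametrization.
For Theorem \ref{thmB} we add slowly expanding coordinates, in which the required time change becomes flat enough for Whitney's extension theorem.

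Several ingredients are classical.
Deriving hyperbolicity from a contraction on a space of trajectories is the principle of the anti-integrable limit \cite{AA90}.
The steering law is a local form of McShane's extension formula \cite{McS34}, applied to a Fr\'echet distance between curves.
Replacing delays by exponential moments is familiar from delay equations, and the slow coordinates play the role of Assouad's snowflake embedding \cite{Ass83}.
We do not control the dimension of the model.
Unlike in \cite{DMS24}, its invariant laminations need not be smooth, so we make no claim about rates of mixing.

\medskip
Section \ref{sec:prelim} collects definitions and standard facts.
We prove Theorem \ref{thmA} in Section \ref{sec:orbit}, and restore the time parameter in Section \ref{sec:time}.
Section \ref{sec:sphere} passes to spheres and to groupoid homology, and Section \ref{sec:groups} treats geodesic flows.

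\section{Preliminaries}\label{sec:prelim}

\subsection{Flows}

A \emph{flow} is a continuous action $\phi$ of $\R$ without fixed points on a compact metric space $(X,d)$.
A \emph{conjugacy} is an equivariant homeomorphism, and an \emph{orbit equivalence} is a homeomorphism taking oriented orbits to oriented orbits.
A flow is \emph{irreducible} if it has a dense orbit and dense periodic points.

Let $I$ be an interval containing $0$.
We say that $x$ and $y$ are \emph{$\delta$-close on $I$} if there is a continuous $\sigma\colon I\to\R$ with $\sigma(0)=0$ and $d(\phi_tx,\phi_{\sigma(t)}y)\le\delta$ for all $t\in I$.
We use three properties.
\begin{itemize}
\item The flow is \emph{expansive} \cite{BW72} if for each $\eps>0$ there is $\delta>0$ such that, whenever $x,y$ are $\delta$-close on $\R$, we have $y=\phi_ux$ with $|u|\le\eps$.
\item It is \emph{exponentially expansive} if there are $C,\lambda>0$ such that for each $\eps>0$ there is $\delta>0$ with the following property. Whenever $x,y$ are $\delta$-close on $[-T,T]$, there is $u\in[-\eps,\eps]$ with
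\[
d(\phi_tx,\phi_{t+u}y)\le Ce^{-\lambda(T-|t|)}\qquad(|t|\le T).
\]
\item It has the \emph{splicing property} if for each $\eps>0$ there is $\delta>0$ such that, whenever $d(x,y)\le\delta$, there is $z$ for which $x,z$ are $\eps$-close on $(-\infty,0]$ and $y,z$ are $\eps$-close on $[0,\infty)$.
\end{itemize}
The second property implies the first, by letting $T\to\infty$.
The first and third are invariant under orbit equivalence.

\subsection{Hyperbolic sets}\label{sec:hyp}

Our general reference is \cite{FH19}.
Let $\Lambda$ be a compact invariant set of a $C^1$ vector field $V$ with no zeros on $\Lambda$.
It is \emph{hyperbolic} if the tangent bundle over $\Lambda$ has an invariant splitting $E^s\oplus\R V\oplus E^u$ with uniform exponential contraction and expansion.
It is \emph{locally maximal} if it is the largest invariant set in one of its neighborhoods.
The \emph{linear Poincar\'e flow} is the flow induced by the derivative on the normal bundle to $V$.
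We use the following facts.

\begin{enumerate}
\item[(H1)] $\Lambda$ is hyperbolic if and only if its linear Poincar\'e flow has a uniform exponential dichotomy \cite{Doe87}.
\item[(H2)] (Perron's criterion \cite{Cop78}.) Let $A(s)$ be a bounded continuous matrix function on $\R$.
Then $\xi'=A\xi$ has an exponential dichotomy if and only if, for each bounded continuous $g$, the equation $\xi'=A\xi+g$ has a unique bounded solution, with $\|\xi\|_\infty\le C\|g\|_\infty$.
The dichotomy constants depend only on $C$ and $\|A\|_\infty$.
\item[(H3)] A hyperbolic set persists, up to orbit equivalence, under $C^1$-small perturbations of $V$ \cite{FH19}.
\item[(H4)] A hyperbolic set is locally maximal if and only if it has local product structure \cite{FH19}, that is, if and only if the flow on it has the splicing property.
\end{enumerate}
By (H1) and (H2), hyperbolicity is preserved by $C^1$ time changes, and by block triangular extensions of the linear Poincar\'e flow by a system with an exponential dichotomy.

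\subsection{Smale flows}

Let $W^s_\eps(x)$ be the set of $y$ such that $d(\phi_tx,\phi_ty)$ is at most $\eps$ for $t\ge0$ and tends to $0$ as $t\to\infty$.
Define $W^u_\eps(x)$ by reversing time.
A flow is a \emph{Smale flow} \cite{Pol87} if there are $C,\lambda>0$ such that the following hold for all small $\eps>0$.
\begin{itemize}
\item For $y\in W^s_\eps(x)$ and $t\ge0$ we have $d(\phi_tx,\phi_ty)\le Ce^{-\lambda t}d(x,y)$, and similarly for $W^u_\eps$.
\item If $x,y$ are close enough, there is a unique $v(x,y)\in[-\eps,\eps]$ such that $W^u_\eps(\phi_{v(x,y)}x)$ meets $W^s_\eps(y)$. The intersection is a single point $\langle x,y\rangle$, and both $v$ and $\langle\cdot,\cdot\rangle$ are continuous.
\end{itemize}
Locally maximal hyperbolic sets are Smale flows.
A Smale flow has the splicing property, with $z=\langle x,y\rangle$.
The next lemma goes back to Bowen \cite{Bow73}.

\begin{lemma}\label{lem:exp}
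Smale flows, and flows on hyperbolic sets, are exponentially expansive.
\end{lemma}

\begin{proof}
Take $\delta$ for which the bracket is defined for both $\eps$ and $\eps/2$, and let $x,y$ be $\delta$-close on $[-T,T]$ through $\sigma$.
Put $z_t=\langle\phi_tx,\phi_{\sigma(t)}y\rangle$ and $v_t=v(\phi_tx,\phi_{\sigma(t)}y)$.
By uniqueness of the bracket, $\phi_{-\sigma(t)}z_t$ and $v_t+t-\sigma(t)$ are locally constant, hence constant.
In particular $|\sigma(t)-t|\le2\eps$.
Applying the contraction estimates to $z_T$ and $z_{-T}$, we get
\[
d(\phi_tz_0,\phi_{t+v_0}x)\le C\eps e^{-\lambda(\sigma(T)-t)},\qquad
d(\phi_tz_0,\phi_ty)\le C\eps e^{-\lambda(t-\sigma(-T))}
\]
for $\sigma(-T)\le t\le\sigma(T)$.
This gives the claim with $u=-v_0$, after enlarging $C$.
For a hyperbolic set the same proof applies, with the bracket taken in the ambient manifold.
\end{proof}

\section{Realization up to orbit equivalence}\label{sec:orbit}

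\begin{theorem}\label{thm:orbit}
A flow is expansive if and only if it is orbit equivalent to a hyperbolic set of a polynomial vector field on some $\R^l$.
\end{theorem}

The `if' part follows from Lemma \ref{lem:exp}.
For the converse it is enough, by (H3) and polynomial approximation in the $C^1$ norm, to find a smooth vector field.

Fix an expansive flow $(X,\phi)$.
Its periods are bounded below, so after multiplying time by a constant we may assume that $\phi_ux\ne x$ for $0<|u|\le4$.
Let $c$ be a constant $\delta$ given by expansiveness for $\eps=1/2$.

\subsection{Orbits as curves}\label{sec:curves}

Let $\mathcal S$ be the linear span of the functions $x\mapsto\int\kappa(t)f(\phi_tx)\,dt$, where $\kappa\in C_c^\infty(\R)$ and $f$ is Lipschitz on $(X,d)$.
It is dense in $C(X)$.
Its elements are smooth along orbits, and their derivatives along the flow are continuous on $X$.

\begin{lemma}\label{lem:e}
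There are $e\colon X\to\R^m$ with coordinates in $\mathcal S$, and $c_0>0$, such that each curve $\gamma_x(s)=e(\phi_sx)$ is an immersion, injective on $[-2,2]$, and $|e(x)-e(y)|\le c_0$ implies $d(x,y)<c$.
\end{lemma}

\begin{proof}
For $f\in\mathcal S$, the function $\int_0^1f\circ\phi_t\,dt$ lies in $\mathcal S$ and has derivative $f\circ\phi_1-f$ along the flow.
For a given $x$, this is nonzero at $x$ for a suitable $f$.
By compactness, finitely many functions make all the curves immersions.
They are then injective on intervals of some fixed length $u_0$.
The pairs $(x,\phi_ux)$ with $u_0\le|u|\le4$, together with the pairs at distance at least $c$, form a compact set disjoint from the diagonal.
We add finitely many functions which separate these pairs.
\end{proof}

The embedded arcs $\gamma_x|_{[-2,2]}$ form a compact family in the $C^\infty$ topology.
Hence there is $\rho>0$ with the following properties.
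Each $z$ in the open ball $B_x$ of radius $\rho$ about $e(x)$ has a unique nearest point $\gamma_x(s_x(z))$ on this arc.
We have $|s_x(z)|\le1/2$, and $s_x(z)=0$ when $z-e(x)\perp\gamma_x'(0)$.
Moreover $s_x$ is smooth, and each of its derivatives is bounded and continuous in $(x,z)$.
Uniqueness of nearest points gives
\begin{equation}\label{eq:shift}
s_{\phi_ux}(z)=s_x(z)-u\qquad(|u|\le1,\ z\in B_x\cap B_{\phi_ux}).
\end{equation}

Choose a parallel orthonormal frame $O_x(s)\colon\R^{m-1}\to\gamma_x'(s)^\perp$ of the normal bundle, and put
\[
\Theta_x(s,v)=\gamma_x(s)+O_x(s)v\qquad(s\in\R,\ |v|<\rho).
\]
After decreasing $\rho$, this is a local diffeomorphism with $(D\Theta_x)^{-1}$ uniformly bounded.
The frame is unique up to a constant orthogonal matrix, and nothing below depends on its choice.
In these coordinates, the vector field $(1,-v)$ is given on $B_x$ by
\[
F_x(z)=\Bigl(1-\frac{\langle n,\gamma_x''(s)\rangle}{|\gamma_x'(s)|^2}\Bigr)\gamma_x'(s)-n,
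\qquad s=s_x(z),\quad n=z-\gamma_x(s).
\]
By \eqref{eq:shift}, $F_{\phi_ux}=F_x$ on $B_x\cap B_{\phi_ux}$ for $|u|\le1$.
We extend $F_x$ to $\R^m$ by multiplying it with a fixed smooth cutoff function of $|z-e(x)|$, equal to $1$ on $[0,3\rho/4]$ and supported in $[0,\rho)$.
Write $\|\cdot\|_x$ for the $C^1$ norm on the ball of radius $\rho/2$ about $e(x)$.

Fix $\delta=\min(\rho/16,c_0/4)$.

\begin{lemma}\label{lem:window}
There is $K_0\ge1$ with the following properties.
Suppose that $\sigma\colon[-L,L]\to\R$ is continuous, $\sigma(0)=0$, and $|\gamma_y(t)-\gamma_x(\sigma(t))|\le4\delta$ for $|t|\le L$.
\begin{enumerate}
\item We have $|\sigma|\le K_0L+1$.
\item For each $\omega>0$, if $L$ is large enough in terms of $\omega$, then $\|F_y-F_x\|_x\le\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\tilde\sigma(t)=\sigma(t)+s_{\phi_{\sigma(t)}x}(\gamma_y(t))$.
By \eqref{eq:shift}, near any $t_0$ we have $\tilde\sigma(t)=\sigma(t_0)+s_{\phi_{\sigma(t_0)}x}(\gamma_y(t))$.
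So $\tilde\sigma$ is $K_0$-Lipschitz for a uniform $K_0$.
Since $|\tilde\sigma-\sigma|\le1/2$, we obtain (1).
Note also that $|\gamma_y(t)-\gamma_x(\tilde\sigma(t))|\le4\delta$.

If (2) fails, take counterexamples with $L\to\infty$, and pass to a limit of $x$, $y$, and $\tilde\sigma$.
The limit satisfies $\|F_y-F_x\|_x\ge\omega$, $|e(x)-e(y)|\le4\delta$, and $|\gamma_y(t)-\gamma_x(\tilde\sigma(t))|\le c_0$ for all $t\in\R$.
As $|\tilde\sigma(0)|\le1/2$, expansiveness gives $y=\phi_ux$ with $|u|\le1$.
Both cutoffs equal $1$ on the ball of radius $\rho/2$ about $e(x)$, so $F_y=F_x$ there. This is a contradiction.
\end{proof}

\subsection{Paths near an orbit}\label{sec:paths}

Put $\eta=\min(\delta/12,1/4)$.
Let $\cP$ be the complete metric space of continuous functions $p=(a,b)\colon\R\to\R\times\R^{m-1}$ with $\|p\|=\sup_s\max(|a(s)|,|b(s)|)\le\eta$.
We call them \emph{controls}.
Given $x\in X$ and $p\in\cP$, define
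\[
t_p(s)=\int_0^s(1+a),\qquad v_p(s)=\int_{-\infty}^se^{s'-s}b(s')\,ds',\qquad z_p(t_p(s))=\Theta_x(s,v_p(s)).
\]
Then $|v_p|\le\eta$, and there is $K_1\ge1$ bounding the path $z_p$ and its derivative for all $x$ and $p$.
For two controls $p,q$, put $\beta=\|p-q\|$ and $\tau=t_q\circ t_p^{-1}$. Then
\begin{equation}\label{eq:tau}
\tau(0)=0,\qquad|\tau'-1|\le2\beta,\qquad|z_q(\tau(t))-z_p(t)|\le\beta,
\end{equation}
and consequently
\begin{equation}\label{eq:drift}
|z_q(t)-z_p(t)|\le2K_1\beta(1+|t|).
\end{equation}

Fix a smooth probability density $\kappa$ supported in $[-\eta/K_1,\eta/K_1]$, so that $|\kappa*z_p-z_p|\le\eta$.
For $u$ in this interval we have $|\tau(t)-u-\tau(t-u)|\le2\beta\eta/K_1$.
Hence \eqref{eq:tau} gives
\begin{equation}\label{eq:moll}
|(\kappa*z_q)(\tau(t))-(\kappa*z_p)(t)|\le2\eta\beta+\beta\le2\beta.
\end{equation}

\subsection{The vector field}

Let $\omega\in(0,1)$, to be chosen later.
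In the rest of this section, $K$ stands for constants which depend only on the data of Sections \ref{sec:curves} and \ref{sec:paths}, and not on $\omega$.
Take $L$ as in Lemma \ref{lem:window}(2), and put
\[
L'=K_0L+1,\qquad J=[-2L',2L'],\qquad\zeta=\frac{\eta}{4K_1L'}.
\]

For a bounded continuous path $z\colon\R\to\R^m$, let $\bw(z)\in\R^{2Nm}$ be the list of moments
\[
w_k^\pm=\int_0^\infty e^{-ku}z(\pm u)\,du\qquad(1\le k\le N).
\]
The function $t\mapsto\bw(z(t+\cdot))$ is the unique bounded solution of
\begin{equation}\label{eq:filter}
\dot w_k^+=kw_k^+-z,\qquad\dot w_k^-=-kw_k^-+z.
\end{equation}
We abbreviate this system as $\dot w=Aw+Bz$.

\begin{lemma}\label{lem:P}
There are $N$ and a linear map $P\colon\R^{2Nm}\to C^1(J,\R^m)$ such that $Qz=P\bw(z)-\kappa*z$ satisfies
\[
\|Qz\|_{C^1(J)}\le\zeta\sup_u\frac{|z(u)|}{1+|u|}.
\]
\end{lemma}

\begin{proof}
The functions $e^{-k|u|}1_{\{\pm u>0\}}$, $k\ge1$, span a dense subspace of $L^1(\R,(1+|u|)\,du)$.
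Indeed, for $f\in C_c(0,\infty)$ we can approximate $e^uf(u)$ uniformly by polynomials in $e^{-u}$.
The map $t\mapsto\kappa(t-\cdot)$ from $J$ to this Banach space is $C^1$.
So it can be approximated in the $C^1$ norm by a map into the span of finitely many of these functions.
The coefficients of that map define $P$.
\end{proof}

For $y\in X$ and a continuous path $H\colon J\to\R^m$, put
\[
D_y(H)=\inf_\sigma\max_{|t|\le L}|H(\sigma(t))-\gamma_y(t)|,
\]
where $\sigma$ runs over the continuous maps $[-L,L]\to J$ with $\sigma(0)=0$.
This is continuous in $H$ for the uniform norm.
The point of the next lemma is that the constant $3$ does not depend on $L$.

\begin{lemma}\label{lem:D}
Let $x\in X$ and $\|H_0\|_{C^1(J)}\le\zeta$. For $p\in\cP$ put $H_p=P\bw(z_p)+H_0$.
Then $D_x(H_p)\le\delta/4$.
Moreover, if $D_y(H_p)<2\delta$, then
\[
\|F_y-F_x\|_x\le\omega,\qquad D_y(H_q)\le D_y(H_p)+3\|p-q\|\quad(q\in\cP).
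\]
\end{lemma}

\begin{proof}
We have $H_p=\kappa*z_p+Qz_p+H_0$. Therefore
\begin{equation}\label{eq:Hclose}
|H_p(t)-\gamma_x(t_p^{-1}(t))|\le2\eta+\zeta K_1+\zeta\le3\eta\le\delta/4\qquad(t\in J).
\end{equation}
Taking $\sigma=t_p$ gives the first claim.

Suppose that $\sigma$ gives a value less than $2\delta$ in the definition of $D_y(H_p)$.
By \eqref{eq:Hclose}, Lemma \ref{lem:window} applies to $\sigma_1=t_p^{-1}\circ\sigma$.
So $\|F_y-F_x\|_x\le\omega$ and $|\sigma_1|\le L'$.

Now let $|s|\le L'$, $t=t_p(s)$, and $\beta=\|p-q\|$.
Both $t$ and $\tau(t)=t_q(s)$ lie in $J$, and they differ by at most $L'\beta$.
By \eqref{eq:moll}, \eqref{eq:drift}, and Lemma \ref{lem:P},
\begin{align*}
|H_q(\tau(t))-H_p(t)|&\le2\beta+|Qz_q(\tau(t))-Qz_q(t)|+|Q(z_q-z_p)(t)|+|H_0(\tau(t))-H_0(t)|\\
&\le2\beta+\zeta K_1L'\beta+2\zeta K_1\beta+\zeta L'\beta\le3\beta.
\end{align*}
Using $t_q\circ\sigma_1$ in the definition of $D_y(H_q)$, we obtain the last claim.
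\end{proof}

Define $\cV_0\colon\R^m\times\R^{2Nm}\to\R^m$ coordinatewise by
\begin{equation}\label{eq:V0}
\cV_0^i(z,w)=\inf\Bigl\{F_y^i(z)+\frac{2\omega}{\delta}D_y(Pw)\ :\ y\in X,\ D_y(Pw)<2\delta\Bigr\},
\end{equation}
and by $0$ when there is no such $y$.
It is bounded, and upper semicontinuous on the open set where such a $y$ exists, hence Borel.
Take a smooth probability measure $\mu$ whose support consists of points $(z',w')$ with $|z'|\le\min(\omega,\rho/4)$ and $\|Pw'\|_{C^1(J)}\le\zeta$.
Put $\cV(z,w)=\int\cV_0(z+z',w+w')\,d\mu(z',w')$.
Our smooth vector field on $\R^l=\R^m\times\R^{2Nm}$ is
\[
V(z,w)=(\cV(z,w),\,Aw+Bz),
\]
and we denote its flow by $\psi$.

\begin{proposition}\label{prop:key}
For $x\in X$ and $p\in\cP$, put $R_x(p)=\cV(z_p(0),\bw(z_p))-F_x(z_p(0))$. Then
\[
|R_x(p)|\le K\omega,\qquad|R_x(p)-R_x(q)|\le K\omega\|p-q\|.
\]
\end{proposition}

\begin{proof}
Fix $(z',w')$ in the support of $\mu$, and apply Lemma \ref{lem:D} with $H_0=Pw'$.
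The point $Z_p=z_p(0)+z'$ is within $\rho/2$ of $e(x)$.
Put $E_p=\cV_0(Z_p,\bw(z_p)+w')-F_x(Z_p)$.
Its $i$-th coordinate is the infimum of
\[
(F_y-F_x)^i(Z_p)+\frac{2\omega}{\delta}D_y(H_p)
\]
over $y$ with $D_y(H_p)<2\delta$.
The first term lies in $[-\omega,\omega]$, and the choice $y=x$ gives a total of at most $\omega/2$.
So $|E_p^i|\le\omega$, and the infimum may be restricted to $y$ with $D_y(H_p)\le\delta$.

Let $\beta=\|p-q\|\le2\eta$.
Any such $y$ satisfies $D_y(H_q)\le D_y(H_p)+3\beta<2\delta$, so it also competes in the infimum for $q$.
Since $|Z_p-Z_q|\le\beta$ and $\|F_y-F_x\|_x\le\omega$, we get $E_q^i\le E_p^i+\omega\beta+6\omega\beta/\delta$.
The same holds with $p$ and $q$ exchanged.

Finally, $R_x(p)$ is the $\mu$-average of $E_p+F_x(z_p(0)+z')-F_x(z_p(0))$.
The function $F_x(\cdot+z')-F_x$ has $C^1$ norm at most $K|z'|\le K\omega$, and the claim follows.
\end{proof}

\subsection{The invariant set}

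Fix $x\in X$.
For $p=(a,b)\in\cP$, the function $Y_p(s)=\bigl(v_p(s),\bw(z_p(t_p(s)+\cdot))\bigr)$ is the unique bounded solution of
\begin{equation}\label{eq:open}
v'=-v+b,\qquad w'=(1+a)\bigl(Aw+B\Theta_x(s,v)\bigr).
\end{equation}
Define $\eps_1\in\R$ and $\eps_2\in\R^{m-1}$, as functions of $(s,v,w)$, by
\[
(\eps_1,\eps_2)=D\Theta_x(s,v)^{-1}\bigl(\cV(z,w)-F_{\phi_sx}(z)\bigr),\qquad z=\Theta_x(s,v).
\]
For $|v|\le3\rho/4$, the equation $\dot z=\cV(z,w)$ reads $\dot s=1+\eps_1$, $\dot v=-v+\eps_2$.
Where $1+\eps_1>0$, we can use $s$ as the independent variable.
The trajectories of $V$ are then the solutions of \eqref{eq:open} with the feedback
\[
(a,b)=f_x(s,v,w):=\Bigl(\frac{-\eps_1}{1+\eps_1},\ \frac{\eps_2+\eps_1v}{1+\eps_1}\Bigr).
\]

Put $(T_xp)(s)=f_x(s,Y_p(s))$.
We apply Proposition \ref{prop:key} to the point $\phi_sx$ and the shifted controls.
For small $\omega$ this gives $|\eps_1|\le1/2$ at $(s,Y_p(s))$, and
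\[
\|T_xp\|\le K\omega,\qquad\|T_xp-T_xq\|\le K\omega\|p-q\|.
\]
We now fix $\omega$ with $K\omega\le\eta/2$.
Then $T_x$ is a contraction of $\cP$ with constant at most $1/2$.
Its fixed point $p_x$ satisfies $\|p_x\|\le\eta/2$, and $t\mapsto(z_{p_x}(t),\bw(z_{p_x}(t+\cdot)))$ is a trajectory of $V$.
Let $h(x)$ be its value at $t=0$, and put $\Lambda=h(X)$.
Uniqueness of the fixed point gives $p_{\phi_sx}=p_x(s+\cdot)$, so
\begin{equation}\label{eq:h}
h(\phi_sx)=\psi_{t_{p_x}(s)}h(x).
\end{equation}
Since $\dot s>0$, the field $V$ has no zeros on $\Lambda$.

\begin{proposition}
The map $h\colon X\to\Lambda$ is an orbit equivalence.
\end{proposition}

\begin{proof}
By \eqref{eq:h} it is enough to show that $h$ is continuous and injective.
Let $x_k\to x$.
The functions $Y_{p_{x_k}}$ and their derivatives are uniformly bounded, so the controls $p_{x_k}$ are equicontinuous.
Along a subsequence, the frames and the controls converge locally uniformly.
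By dominated convergence, the limit control is fixed by $T_x$, so it is $p_x$, and $h(x_k)\to h(x)$.

Suppose that $h(x)=h(y)$.
Then the two trajectories coincide, so $|\gamma_x(s)-\gamma_y(\sigma(s))|\le2\eta\le c_0$ for all $s$, where $\sigma=t_{p_y}^{-1}\circ t_{p_x}$.
Hence $y=\phi_ux$ with $|u|\le1/2$.
The first component $z$ of $h(x)=h(y)$ satisfies $s_x(z)=s_y(z)=0$, so $u=0$ by \eqref{eq:shift}.
\end{proof}

\subsection{Hyperbolicity}

The next proposition completes the proof of Theorem \ref{thm:orbit}.

\begin{proposition}\label{prop:hyp}
The set $\Lambda$ is hyperbolic, and its unstable bundle is trivial.
\end{proposition}

\begin{proof}
Fix $x$ and write $p=p_x$.
The hypersurfaces $s=\mathrm{const}$ are uniformly transverse to $V$ along the orbit of $h(x)$.
So the linear Poincar\'e flow, in the time $s$, is the case $\nu=1$ of
\begin{equation}\label{eq:var}
\xi'=(\mathsf M+\nu\,\mathsf N\mathsf F)\xi\qquad(0\le\nu\le1).
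\end{equation}
Here $\mathsf M(s)$ and $\mathsf N(s)$ are the derivatives of the right hand side of \eqref{eq:open} in $(v,w)$ and in $(a,b)$, and $\mathsf F(s)$ is the derivative of $f_x$ in $(v,w)$.
All three are evaluated along $Y_p$, and are bounded uniformly in $x$.

The matrix $\mathsf M$ is block triangular with diagonal blocks $-1$ and $(1+a)A$.
Hence $\xi'=\mathsf M\xi+g$ has a unique bounded solution $\mathsf Gg$, and the operator $\mathsf G$ is bounded uniformly in $x$.

Let $\pi$ be a bounded continuous function with values in $\R\times\R^{m-1}$.
For small $\epsilon$ we have $p+\epsilon\pi\in\cP$.
From \eqref{eq:open}, the difference $Y_{p+\epsilon\pi}-Y_p$ is uniformly $O(\epsilon)$, first in $v$ and then in $w$.
It therefore solves $\xi'=\mathsf M\xi+\epsilon\mathsf N\pi+O(\epsilon^2)$, and equals $\epsilon\mathsf{GN}\pi+O(\epsilon^2)$.
Thus $\mathsf{FGN}\pi$ is the derivative of $T_x$ at $p$ in the direction $\pi$, and $\|\mathsf{FGN}\|\le1/2$.

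A bounded function $\xi$ solves $\xi'=(\mathsf M+\nu\mathsf{NF})\xi+g$ if and only if $\xi=\mathsf G(\nu\mathsf N\pi+g)$, where
\[
\pi=\nu\,\mathsf{FGN}\pi+\mathsf{FG}g.
\]
This equation has a unique solution, bounded by a uniform multiple of $\|g\|_\infty$.
By (H2), the systems \eqref{eq:var} have exponential dichotomies, uniformly in $x$ and $\nu$.
So $\Lambda$ is hyperbolic by (H1).

The unstable spaces of \eqref{eq:var} form a vector bundle over $X\times[0,1]$.
At $\nu=0$ it is the constant space of the variables $w_k^+$, so it is trivial.
\end{proof}

\section{Restoring the time parameter}\label{sec:time}

\begin{theorem}\label{thm:time}
Let $1\le r<\infty$.
A flow is conjugate to a hyperbolic set of a $C^r$ vector field on a Euclidean space if and only if it is exponentially expansive for some compatible metric.
The unstable bundle can be taken to be orientable.
A Smale flow is conjugate to a locally maximal hyperbolic set of such a vector field.
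\end{theorem}

Necessity is Lemma \ref{lem:exp}.
The last assertion follows from the first, together with Lemma \ref{lem:exp} and (H4).
So let $(X,d,\phi)$ be exponentially expansive with exponent $\lambda$.
We apply Section \ref{sec:orbit} with this metric, and keep the smooth field $V$, the set $\Lambda$, and the map $h$.
The constant rescaling of time made there can be undone at the end.
In this section $C$ denotes constants independent of the points under consideration.

\subsection{Slow coordinates}

By Lemma \ref{lem:exp}, $\Lambda$ is exponentially expansive for the Euclidean metric, with some exponent $\lambda_1$.
Choose $\eps_0>0$ such that $|u|\le C|\psi_uy-y|$ for $y\in\Lambda$ and $|u|\le\eps_0$.
Let $\delta_1$ be a constant given by exponential expansiveness of $\Lambda$ for $\eps_0$, and let $\delta_2$ be one given by that of $X$ for $\eps=1$.
We decrease $\delta_1$ so that $|h(x)-h(x')|\le\delta_1$ implies $d(x,x')\le\delta_2$.
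For $y,y'\in\Lambda$, let $T(y,y')\in[0,\infty]$ be the supremum of those $T$ for which $y,y'$ are $\delta_1$-close on $[-T,T]$, with $\sup\emptyset=0$.

Given $\alpha>0$ and a finite set $\Xi\subset\R$, let $S(y)$ be the list of vectors
\[
S^\pm_\xi(y)=\int_0^\infty e^{-(\alpha+i\xi)t}\,\psi_{\pm t}(y)\,dt\in\mathbb C^l\qquad(\xi\in\Xi),
\]
and put $\hat y=(y,S(y))$.
The set $\hat\Lambda=\{\hat y:y\in\Lambda\}$ is invariant under the smooth vector field $\hat V$ given by
\[
\dot y=V(y),\qquad\dot S^+_\xi=(\alpha+i\xi)S^+_\xi-y,\qquad\dot S^-_\xi=-(\alpha+i\xi)S^-_\xi+y.
\]
This is a triangular extension, so $\hat\Lambda$ is hyperbolic.
Its unstable bundle is an extension of that of $\Lambda$ by a trivial bundle, hence orientable.

\begin{lemma}\label{lem:slow}
For each $\alpha\in(0,\lambda_1)$ there is a finite set $\Xi$ such that
\[
e^{-\alpha T(y,y')}\le C|\hat y-\hat y'|\qquad(y,y'\in\Lambda).
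\]
\end{lemma}

\begin{proof}
It is enough to treat pairs with $|y-y'|$ small.
Then $T=T(y,y')$ is large, and we may assume that it is finite.
Apply exponential expansiveness on $[-T+1,T-1]$.
As $\Lambda$ is bounded, we get $u$ with $|u|\le\eps_0$ such that $\Delta(t)=\psi_ty-\psi_{t+u}y'$ satisfies
\begin{equation}\label{eq:Delta}
|\Delta(t)|\le Ce^{-\lambda_1(T-|t|)}\quad(t\in\R),\qquad|u|\le C\bigl(|y-y'|+e^{-\lambda_1T}\bigr).
\end{equation}
In particular $u$ is small.
If $|\Delta|\le\delta_1/2$ on $[-T-1,T+1]$, then $y,y'$ are $\delta_1$-close on this interval through $\sigma(t)=t+u\min(|t|,1)$, which is impossible.
So there is $t_0$ with $|t_0|\le T+1$ and $|\Delta(t_0)|>\delta_1/2$.
By \eqref{eq:Delta}, $|t_0|\ge1$.
We treat the case $t_0>0$; the other case uses $S^-$ in the same way.

Put $f(t)=e^{-\alpha t}\Delta(t_0+t)$ for $t\ge-t_0$, and $f(t)=0$ otherwise.
Then
\[
|f(t)|\le Ce^{-\alpha t}\quad(t\ge0),\qquad|f(t)|\le Ce^{(\lambda_1-\alpha)t}\quad(t\le0),\qquad|f(0)|>\delta_1/2.
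\]
Moreover $|f'|\le C|f|$ on $(-t_0,\infty)$, because $V$ is Lipschitz on $\Lambda$.
Hence all functions $f$ arising in this way lie in a compact subset of $L^1(\R,\R^l)$ which does not contain $0$.
The Fourier transform is injective, so there are a finite set $\Xi$ and $c_1>0$ such that $\max_{\xi\in\Xi}|\hat f(\xi)|\ge c_1$ for all of them.

Now $S^+_\xi(y)-S^+_\xi(\psi_uy')=e^{-(\alpha+i\xi)t_0}\hat f(\xi)$, and $|S(\psi_uy')-S(y')|\le C|u|$.
With \eqref{eq:Delta}, this gives
\[
c_1e^{-\alpha(T+1)}\le C|\hat y-\hat y'|+Ce^{-\lambda_1T}.
\]
As $\alpha<\lambda_1$, the last term can be absorbed when $T$ is large.
\end{proof}

\subsection{The time change}

\begin{proof}[Proof of Theorem \ref{thm:time}]
Choose $\alpha<\lambda_1$ with $0<\alpha\le\lambda/(2r+2)$, and take $\Xi$ from Lemma \ref{lem:slow}.
For $x\in X$, define a smooth function on $B_x\times\R^{2Nm}$ by
\[
G_x(z,w)=Ds_x(z)\,\cV(z,w).
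\]
We also regard it as a function on the extended space, independent of $S$.
Its value at $y=h(x)$ is the rate $\dot s=1/t_{p_x}'(0)>0$.
Suppose that there is a $C^r$ function $g$ with $g(\hat y)=G_x(y)$ whenever $y=h(x)$.
Then by \eqref{eq:h}, the map $x\mapsto\widehat{h(x)}$ conjugates $\phi$ to the flow of $\hat V/g$ on $\hat\Lambda$.
This set remains hyperbolic, and cutting off $\hat V/g$ away from it proves the theorem.

To construct $g$, let $y=h(x)$ and $y'=h(x')$ be close, and let $T<T(y,y')$ be large.
By \eqref{eq:h} and the choice of $\delta_1$, the points $x,x'$ are $\delta_2$-close on $[-T/2,T/2]$.
So there is $u\in[-1,1]$ such that
\[
d(\phi_tx,\phi_{t+u}x')\le Ce^{-\lambda(T/2-|t|)}\qquad(|t|\le T/2).
\]
The coordinates of $e$ lie in $\mathcal S$.
Hence $\gamma_x-\gamma_{\phi_ux'}$ has norm $O(e^{-\lambda T/2})$ in $C^{r+3}([-2,2])$.
Applying the implicit function theorem to $\langle z-\gamma(s),\gamma'(s)\rangle=0$, we get the same bound for $s_x-s_{\phi_ux'}$ in the $C^{r+1}$ norm on the ball of radius $\rho/2$ about $e(x)$.
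On this ball $Ds_{\phi_ux'}=Ds_{x'}$, by \eqref{eq:shift}.
Letting $T$ tend to $T(y,y')$ and using Lemma \ref{lem:slow}, we obtain
\[
|\partial^jG_x(y')-\partial^jG_{x'}(y')|\le Ce^{-\lambda T(y,y')/2}\le C|\hat y-\hat y'|^{r+1}
\]
for all multi-indices $j$ with $|j|\le r$.

Assign to $\hat y$ the $r$-jet of $G_x$ at $\hat y$.
The functions $G_x$ are uniformly bounded in $C^{r+1}$ near $h(x)$.
By Taylor's formula and the last estimate, the Whitney remainders of order $j$ between $\hat y$ and $\hat y'$ are $O(|\hat y-\hat y'|^{r+1-|j|})$.
Whitney's extension theorem \cite{Whi34} now provides $g$.
\end{proof}

\begin{remark}\label{rem:sharp}
Theorem \ref{thm:time} is false for $r=\infty$.
There is a suspension of a shift of finite type with H\"older roof function whose zeta function has no meromorphic continuation to $\mathbb C$ \cite{Pol86}, and such suspensions are Smale flows \cite{Pol87}.
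On the other hand, the zeta function of a basic set of a $C^\infty$ flow is meromorphic on $\mathbb C$ \cite{DG18,BWS21}.
\end{remark}

\section{Basic sets and groupoid homology}\label{sec:sphere}

\subsection{Axiom A flows on spheres}

\begin{proposition}\label{prop:sphere}
Let $\Lambda$ be an irreducible locally maximal hyperbolic set of a $C^r$ vector field $V$ on $\R^l$, where $1\le r\le\infty$.
Then there is a structurally stable $C^r$ Axiom~A flow on $S^{l+1}$ whose basic sets are a source, a sink, and two sets conjugate to $\Lambda$.
\end{proposition}

\begin{proof}
Let $U$ be a compact neighborhood of $\Lambda$ in which $\Lambda$ is the largest invariant set.
We cut off $V$ away from $U$ and regard it as a vector field on $S^l$.
Take a smooth $\varrho\colon S^l\to[0,1]$ which vanishes near $\Lambda$ and equals $1$ near the closure of $S^l\setminus U$.
There is $t_0>0$ such that every orbit not contained in $U$ has $\varrho=1$ on some time interval of length $t_0$.

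Let $k\colon\R\to[-1,1]$ be smooth, negative on $(-1,0)$, positive outside $[-1,0]$, with simple zeros at $-1$ and $0$, and equal to $1$ outside $[-2,2]$.
Let $\chi\ge0$ be smooth, equal to $1$ on $[-2,2]$, and supported in $(-3,3)$.
Take $C$ with $(C-1)t_0>1$, and consider the flow on $S^l\times\R$ given by
\[
\dot y=\chi(\theta)V(y),\qquad\dot\theta=k(\theta)+C\chi(\theta)\varrho(y).
\]
Under $(y,\theta)\mapsto e^\theta y$ it extends to $S^{l+1}=\R^{l+1}\cup\{\infty\}$, with a hyperbolic source at $0$ and a hyperbolic sink at $\infty$.

We have $\dot\theta>0$ for $\theta\notin[-1,0]$.
So an orbit that reaches $\theta>0$ tends to the sink, and one that reaches $\theta<-1$ comes from the source.
If an orbit stays in $S^l\times[-1,0]$, then $y$ stays in $U$, since otherwise $\theta$ would increase by more than $1$.
Such an orbit therefore lies in $\Lambda\times[-1,0]$.
Near this set, our flow is the product of the flows of $V$ and $k$.

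Each level $\theta\notin[-1,0]$ bounds a trapping region, so the chain recurrent set lies in the union of the two poles and $\Lambda\times[-1,0]$.
The flow on the chain recurrent set is itself chain recurrent \cite{Con78}, and $\theta$ strictly decreases on $\Lambda\times(-1,0)$.
Hence the chain recurrent set consists of the poles and $\Lambda\times\{-1,0\}$, and Axiom~A holds.

Strong transversality is automatic along orbits with an end at a pole.
At a point $(y,\theta)\in\Lambda\times[-1,0]$, the weak stable and weak unstable manifolds are tangent to $E^s\oplus\R V$ and $E^u\oplus\R V$, respectively.
The first is also tangent to $\partial_\theta$ if $\theta<0$, and the second if $\theta>-1$.
So they are transverse, and the flow is structurally stable by Robinson's theorem \cite{Rob75}.
\end{proof}

\begin{corollary}\label{cor:sphere}
An irreducible Smale flow is conjugate, for each finite $r\ge1$, to a basic set of a structurally stable $C^r$ Axiom~A flow on a sphere.
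An irreducible expansive flow with the splicing property is orbit equivalent to a basic set of a structurally stable real analytic Axiom~A flow on a sphere.
\end{corollary}

\begin{proof}
Combine Proposition \ref{prop:sphere} with Theorem \ref{thm:time}, or with Theorem \ref{thm:orbit} and (H4).
In the second case, we then approximate the vector field by an analytic one and use structural stability.
\end{proof}

\subsection{Groupoid homology}

Let $(X,\phi)$ be an irreducible Smale flow.
Two points $x,y$ are \emph{unstably equivalent} if $d(\phi_{-t}x,\phi_{-t}y)\to0$ as $t\to\infty$.
The weak stable set of a periodic orbit is dense in $X$, and locally compact in its leaf topology.
So it has a relatively compact open subset $T$ meeting every equivalence class.
As in \cite{PS99}, the restriction of the relation to $T$ is an \'etale groupoid $G$, with the topology given by the local holonomy maps.
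We write $H_\bullet(G,\underline\Z)$ for its Crainic--Moerdijk homology \cite{CM00}.

We need the following case of \cite[Theorem B]{PY}.
Let $\tilde G$ be a locally compact principal groupoid whose range map is a fiber bundle with fiber $\R^n$, and whose orbits are continuously oriented.
If $G$ is its restriction to a finite dimensional generalized transversal, then $H_k(G,\underline\Z)\cong H_c^{n-k}(\tilde G^{(0)};\Z)$.

\begin{theorem}\label{thm:homology}
There are an integer $n$ and a compact manifold with boundary $M$ such that $H_k(G,\underline\Z)\cong\tilde H^{n-k}(M;\Z)$ for all $k$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:time} with $r=3$, and then Proposition \ref{prop:sphere}.
Denote the resulting flow by $\psi$, and identify $X$ with the basic set at $\theta=-1$.
Its unstable bundle $E^u$ is orientable; let $n$ be the rank.
Let $W$ be the set of points tending to $X$ in negative time.

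By the proof of Proposition \ref{prop:sphere}, every orbit in $W\setminus X$ tends to the sink.
So the filtration theorem \cite{FH19} gives a compact manifold with boundary $M$, with the flow pointing inwards, such that $\bigcap_{t\ge0}\psi_t(M)=W\cup\{\infty\}$.
The inclusions $\psi_t(M)\subset M$ are homotopy equivalences.
By continuity of \v Cech cohomology, $H_c^\bullet(W;\Z)\cong\tilde H^\bullet(M;\Z)$.

As no orbit outside $X$ is homoclinic to $X$, the local strong unstable manifolds of points of $X$ fill a neighborhood of $X$ in $W$.
Hence the strong unstable manifolds $W^{uu}(x)$, $x\in X$, form a lamination of $W$ with complete transversal $T$.
Its leaves are contractible, so its holonomy groupoid $\tilde G$ is principal, and $\tilde G|_T=G$.
An orientation of $E^u$ is invariant under the flow, and it orients the leaves continuously.

It remains to check that the range map of $\tilde G$ is a fiber bundle, and it is enough to do so over $T$.
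Take an adapted Riemannian metric, so that near $X$ the backward flow strictly contracts small leafwise distances.
Let $\exp$ be the leafwise exponential map, and fix a small $\eps>0$.
For a unit vector $v\in E^u_x$, let $v_t$ be the normalization of $D\psi_{-t}v$, and put
\[
\Phi_x(av)=\exp_x(a\eps v)\quad(0\le a\le1),\qquad\Phi_x((1+t)v)=\psi_t\bigl(\exp_{\psi_{-t}x}(\eps v_t)\bigr)\quad(t\ge0).
\]
If $y\in W^{uu}(x)$ is at leafwise distance at least $\eps$ from $x$, then $\psi_{-t}x$ and $\psi_{-t}y$ are at distance $\eps$ for exactly one $t\ge0$.
So $\Phi_x\colon E^u_x\to W^{uu}(x)$ is a homeomorphism, and it depends continuously on $x$.
The duality theorem now gives the claim.
\end{proof}

\section{Geodesic flows of hyperbolic groups}\label{sec:groups}

Let $\Gamma$ be a non-elementary torsion-free hyperbolic group, and let $\partial^2\Gamma$ be the space of pairs of distinct boundary points.
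We use the following facts from \cite[Section 8]{Gro87} and \cite{Min05}.
There is a proper metric space $\tilde X$, quasi-isometric to $\Gamma$, with a proper cocompact isometric action of $\Gamma$ and a commuting continuous action $\phi$ of $\R$.
The orbits of $\phi$, called \emph{lines}, are uniform quasi-geodesics.
There is a homeomorphism $\tilde X\cong\partial^2\Gamma\times\R$ under which $\phi$ is translation in $\R$, and whose first component records the endpoints $(x^-,x^+)$ of the line through $x$.

The \emph{geodesic flow} of $\Gamma$ is the flow on the compact space $X=\tilde X/\Gamma$.
It is irreducible, because $\Gamma$ acts topologically transitively on $\partial^2\Gamma$ and the pairs of fixed points of its elements are dense.

\begin{lemma}\label{lem:gromov}
The geodesic flow of $\Gamma$ is expansive and has the splicing property.
\end{lemma}

\begin{proof}
The covering $\tilde X\to X$ is an isometry on balls of a fixed radius, so we work in $\tilde X$.
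Two facts follow from cocompactness.
\begin{enumerate}
\item If $d(x,\phi_ux)$ is small, then $|u|$ is small, uniformly in $x$. Indeed, $|u|$ is bounded because lines are uniform quasi-geodesics, and $\phi$ is free.
\item Points $x,y$ with $(y^-,y^+)=(x^+,x^-)$ are at distance bounded away from $0$. Indeed, such pairs form a closed invariant set disjoint from the diagonal.
\end{enumerate}
If $x,y$ are $\delta$-close on $\R$, then their lines have the same set of endpoints.
For small $\delta$, the lines coincide by (2), and then (1) gives expansiveness.

We claim that for each $\eps'>0$ there is $\delta>0$ such that, if $d(y,z)\le\delta$ and $y^+=z^+$, then each point $\phi_ty$, $t\ge0$, is within $\eps'$ of the line of $z$.
Otherwise there are counterexamples $y_k,z_k,t_k$ with $d(y_k,z_k)\to0$.
By uniform continuity of the flow on bounded time intervals, $t_k\to\infty$.
By stability of quasi-geodesics, the forward rays of $y_k$ and $z_k$ are at uniformly bounded Hausdorff distance.
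Choose $u_k$ with $d(\phi_{t_k}y_k,\phi_{u_k}z_k)$ bounded, translate these two points into a compact set by an element of $\Gamma$, and pass to limits $y_\infty,z_\infty$.
Then $y_\infty^+=z_\infty^+$, and the whole line of $y_\infty$ is at bounded distance from that of $z_\infty$.
So the two lines coincide.
But $y_\infty$ is at distance at least $\eps'$ from the line of $z_\infty$, a contradiction.

In the situation of the claim, choose $u_0=0$ and $u_j$ with $d(\phi_jy,\phi_{u_j}z)\le2\eps'$ for $j\ge1$.
By (1), the differences $u_{j+1}-u_j$ are close to $1$.
Interpolating linearly, we see that $y,z$ are $\eps$-close on $[0,\infty)$, for any given $\eps$, if $\eps'$ and $\delta$ are small.
The same holds with time reversed.
Finally, if $x$ and $y$ are close, the product structure of $\tilde X$ gives a point $z$ close to both with $(z^-,z^+)=(x^-,y^+)$.
This proves the splicing property.
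\end{proof}

Together with Corollary \ref{cor:sphere}, this gives the following.

\begin{theorem}\label{thm:groups}
The geodesic flow of $\Gamma$ is orbit equivalent to a basic set of a structurally stable real analytic Axiom~A flow on a sphere.
\end{theorem}

The closed orbits of this basic set correspond to the primitive conjugacy classes of $\Gamma$, and its zeta function is meromorphic on $\mathbb C$ by \cite{DG18,BWS21}.
The theorem applies in particular to the nonlinear groups of \cite{CST19}.

When $\Gamma$ comes with a negatively curved geometry, we can also keep the lengths.

\begin{corollary}
Let $Y$ be a compact locally $\mathrm{CAT}(-1)$ space with non-elementary fundamental group.
For each finite $r\ge1$, its geodesic flow is conjugate to a basic set of a structurally stable $C^r$ Axiom~A flow on a sphere.
In particular, the lengths of the closed geodesics of $Y$ are the periods of that basic set.
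\end{corollary}

\begin{proof}
This flow is an irreducible Smale flow \cite{CLT20}, so Corollary \ref{cor:sphere} applies.
\end{proof}

\begin{thebibliography}{DMS25}
\small

\bibitem[AA90]{AA90} S. Aubry and G. Abramovici, \emph{Chaotic trajectories in the standard map. The concept of anti-integrability}, Phys. D \textbf{43} (1990), 199--219.

\bibitem[Ass83]{Ass83} P. Assouad, \emph{Plongements lipschitziens dans $\R^n$}, Bull. Soc. Math. France \textbf{111} (1983), 429--448.

\bibitem[BWS21]{BWS21} Y. Borns-Weil and S. Shen, \emph{Dynamical zeta functions in the nonorientable case}, Nonlinearity \textbf{34} (2021), 7322--7334.

\bibitem[Bow72]{Bow72} R. Bowen, \emph{One-dimensional hyperbolic sets for flows}, J. Differential Equations \textbf{12} (1972), 173--179.

\bibitem[Bow73]{Bow73} R. Bowen, \emph{Symbolic dynamics for hyperbolic flows}, Amer. J. Math. \textbf{95} (1973), 429--460.

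\bibitem[BW72]{BW72} R. Bowen and P. Walters, \emph{Expansive one-parameter flows}, J. Differential Equations \textbf{12} (1972), 180--193.

\bibitem[CST19]{CST19} R. Canary, M. Stover, and K. Tsouvkas, \emph{New nonlinear hyperbolic groups}, Bull. Lond. Math. Soc. \textbf{51} (2019), 547--553.

\bibitem[Con78]{Con78} C. Conley, \emph{Isolated invariant sets and the Morse index}, CBMS Regional Conference Series 38, Amer. Math. Soc., 1978.

\bibitem[CLT20]{CLT20} D. Constantine, J.-F. Lafont, and D. J. Thompson, \emph{Strong symbolic dynamics for geodesic flows on $\mathrm{CAT}(-1)$ spaces and other metric Anosov flows}, J. \'Ec. polytech. Math. \textbf{7} (2020), 201--231.

\bibitem[Cop78]{Cop78} W. A. Coppel, \emph{Dichotomies in stability theory}, Lecture Notes in Math. 629, Springer, 1978.

\bibitem[CM00]{CM00} M. Crainic and I. Moerdijk, \emph{A homology theory for \'etale groupoids}, J. Reine Angew. Math. \textbf{521} (2000), 25--46.

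\bibitem[DMS24]{DMS24} B. Delarue, D. Monclair, and A. Sanders, \emph{Locally homogeneous Axiom A flows I: projective Anosov subgroups and exponential mixing}, arXiv:2403.14257.

\bibitem[DMS25]{DMS25} B. Delarue, D. Monclair, and A. Sanders, \emph{Locally homogeneous Axiom A flows II: geometric structures for Anosov subgroups}, arXiv:2502.20195.

\bibitem[Doe87]{Doe87} C. I. Doering, \emph{Persistently transitive vector fields on three-dimensional manifolds}, Dynamical systems and bifurcation theory, Pitman Res. Notes Math. Ser. 160, 1987, pp. 59--89.

\bibitem[DG18]{DG18} S. Dyatlov and C. Guillarmou, \emph{Afterword: dynamical zeta functions for Axiom A flows}, Bull. Amer. Math. Soc. \textbf{55} (2018), 337--342.

\bibitem[FH19]{FH19} T. Fisher and B. Hasselblatt, \emph{Hyperbolic flows}, European Mathematical Society, 2019.

\bibitem[Gro87]{Gro87} M. Gromov, \emph{Hyperbolic groups}, Essays in group theory, Math. Sci. Res. Inst. Publ. 8, Springer, 1987, pp. 75--263.

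\bibitem[McS34]{McS34} E. J. McShane, \emph{Extension of range of functions}, Bull. Amer. Math. Soc. \textbf{40} (1934), 837--842.

\bibitem[Min05]{Min05} I. Mineyev, \emph{Flows and joins of metric spaces}, Geom. Topol. \textbf{9} (2005), 403--482.

\bibitem[Pol86]{Pol86} M. Pollicott, \emph{Meromorphic extensions of generalised zeta functions}, Invent. Math. \textbf{85} (1986), 147--164.

\bibitem[Pol87]{Pol87} M. Pollicott, \emph{Symbolic dynamics for Smale flows}, Amer. J. Math. \textbf{109} (1987), 183--200.

\bibitem[PY]{PY} V. Proietti and M. Yamashita, \emph{Homology and K-theory of dynamical systems IV. Further structural results on groupoid homology}, arXiv preprint, 2023.

\bibitem[PS99]{PS99} I. F. Putnam and J. Spielberg, \emph{The structure of $C^*$-algebras associated with hyperbolic dynamical systems}, J. Funct. Anal. \textbf{163} (1999), 279--299.

\bibitem[Rob75]{Rob75} C. Robinson, \emph{Structural stability of $C^1$ flows}, Dynamical systems, Warwick 1974, Lecture Notes in Math. 468, Springer, 1975, pp. 262--277.

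\bibitem[Rue78]{Rue78} D. Ruelle, \emph{Thermodynamic formalism}, Addison-Wesley, 1978.

\bibitem[Sha]{Sha} M. Shannon, \emph{Hyperbolic models of transitive topological Anosov flows in dimension three}, arXiv preprint, 2021.

\bibitem[Whi34]{Whi34} H. Whitney, \emph{Analytic extensions of differentiable functions defined in closed sets}, Trans. Amer. Math. Soc. \textbf{36} (1934), 63--89.

\end{thebibliography}
\end{document}
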